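\documentclass[12pt,english,oneside]{amsart}
\usepackage[top=1.16in, bottom=1.16in, left=1.2in, right=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\g}{\mathfrak{g}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\ra}{\rightarrow}
\newcommand{\ve}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\ts}{\otimes}
\newcommand{\s}{\sigma}
\newcommand{\p}{\partial}
\newcommand{\bq}{\mathbf{q}}
\newcommand{\bi}{\mathbf{i}}
\newcommand{\bs}{\mathbf{s}}
\newcommand{\K}{\mathbf{K}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\fI}{\mathfrak{I}}
\newcommand{\fJ}{\mathfrak{J}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\te}{\tilde{e}}
\newcommand{\tf}{\tilde{f}}
\newcommand{\la}{\lambda}
\newcommand{\al}{\alpha}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\id}{\operatorname{id}}

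\newtheorem{definition}{Definition}
\newtheorem{proposition}{Proposition}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}
\newtheorem{example}{Example}

\title[Non-symmetrizable quantum groups]{Non-symmetrizable quantum groups: existence, global bases and rigidity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
A quantum group with divided powers is attached to every generalized Cartan matrix. We determine its defining ideal and give it a positive global basis, whose crystal is the crystal $B(\infty)$ of the path model. We also classify the graded deformations of $U(\n)$. For an indecomposable non-symmetrizable matrix, quantum groups turn out to exist, but only at roots of unity.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Motivations}
The Drinfeld-Jimbo quantum group of a Kac-Moody Lie algebra $\g$ is defined when the generalized Cartan matrix $C=(c_{ij})$ is symmetrizable. Its crystals survive without this hypothesis: the path model of Littelmann \cite{Lit95}, as developed by Joseph and Lamprou \cite{JL}, produces crystals $B(\la)$ and $B(\infty)$ for every $C$. Kashiwara \cite{Kas95} asked whether crystal graphs have a meaning for non-symmetrizable $\g$, and pointed out that no quantum group was known in that case.
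\par
Fang \cite{Fang} turned this question into a programme: define the quantum group, with its specialization and its bar involution, then find the crystal in it and globalize. His candidate is the double of the Nichols algebra with braiding matrix $(q^{c_{ij}})$. He showed on an example that it does not specialize to $U(\g)$, and he obtained a specialization map after replacing $C$ by the symmetric matrix $\frac12(C+C^t)$. This replacement changes the Lie algebra, so the problem for $C$ itself was left open.
\par
In this paper we determine all quantizations of the negative part $U(\n)$ of $U(\g)$ for an arbitrary $C$, and we show that they have global bases which realize the crystals of the path model.

\subsection{Braidings of Cartan type and quiver Hecke algebras}
The braiding matrices that will matter are those satisfying
\begin{equation}\label{Eq:Cartan}
q_{ij}q_{ji}=q_{ii}^{c_{ij}}\quad\text{for all }i,j.
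\end{equation}
They were studied by Andruskiewitsch and Schneider \cite{AS00}, who gave non-symmetrizable examples at roots of unity. Quantum groups with divided powers are usually obtained by specializing a lattice inside an algebra with a generic parameter; see \cite{Lus93}, and \cite{GG}, \cite{AV} for multiparameter and super versions. If $C$ is indecomposable and non-symmetrizable, (\ref{Eq:Cartan}) forces the $q_{ii}$ to have finite order, and there is no generic algebra to start from.
\par
For symmetrizable $C$, Khovanov-Lauda \cite{KL09}, \cite{KL11} and Rouquier \cite{Rou08}, \cite{Rou12} categorified Lusztig's integral form by $\Z$-graded quiver Hecke algebras, and Lauda and Vazirani \cite{LV} showed that the simple modules form the crystal $B(\infty)$. The Grothendieck group is identified there by comparison with the quantum group, which is known in advance. Rouquier's definition of the algebras, however, does not require symmetrizability.

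\subsection{Main ideas and results}
By a quantization of $U(\n)$ over a commutative ring we mean a braided bialgebra of diagonal type, generated by divided powers $F_i^{(n)}$, whose homogeneous components are free of the same ranks as those of $U(\n)$ (Definition \ref{Def:quant}). We prove the following for every generalized Cartan matrix.
\begin{enumerate}
\item A quantization with braiding matrix $\bq=(q_{ij})$ exists if and only if (\ref{Eq:Cartan}) holds. It is then unique, and its defining ideal is generated by the higher order Serre relations (Theorems \ref{Thm:ideal} and \ref{Thm:main}). We denote it by $U_\bq^-$.
\item $U_\bq^-$ has a global basis with positive structure constants. The leading terms of the action of the $F_i^{(n)}$ on this basis form the crystal $B(\infty)$ (Theorems \ref{Thm:crystal} and \ref{Thm:main}).
\item $U_\bq^-$ is one half of a quantum group with a triangular decomposition. Its Weyl modules have global bases with crystals $B(\la)$, and their tensor products have Weyl filtrations given by the tensor product of crystals (Theorem \ref{Thm:modules}).
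\item There is no other candidate, even if the coproduct is given up. Every graded formal deformation of the \emph{algebra} $U(\n)$ is some $U_\bq^-$ after extension of scalars. If $C$ is indecomposable and non-symmetrizable, it is a twist of the trivial deformation (Theorem \ref{Thm:rigid}).
\end{enumerate}
Statements (2) and (3) answer Kashiwara's question. Statement (4) shows that the answer cannot come from a limit $q\ra0$ in a one-parameter deformation, so that this part of the programme of \cite{Fang} has to be abandoned. For symmetrizable $C$, statement (1) gives a presentation of Lusztig's integral form which we have not found in the literature.
\par
The starting point is that quiver Hecke algebras are always graded by the abelian group $\Gamma$ presented by (\ref{Eq:Cartan}). Their Grothendieck groups give a bialgebra $\K$ over $\Z[\Gamma]$ with a distinguished basis. The difficulty is to identify $\K$, since quantum integers may be zero divisors. We use the basis to show that all relations of $\K$ come from rank two. There, in each degree, either an $\mathfrak{sl}_2$-argument or the crystal excludes any relation other than those of Serre type. Statement (4) comes down to the fact that a finite set with few products is a geometric progression.

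\subsection{Constitution of this paper}
Section \ref{Sec:div} collects formulas on divided powers. The bialgebra $\K$ is built in Section \ref{Sec:KLR}, its relations are reduced to rank two in Section \ref{Sec:rank2}, and its crystal is computed in Section \ref{Sec:crystal}. Section \ref{Sec:ideal} contains the existence and uniqueness theorem. Modules are treated in Section \ref{Sec:modules} and deformations in Section \ref{Sec:rigid}.

\section{Recollections on divided powers}\label{Sec:div}

\subsection{The universal base ring}
Let $C=(c_{ij})_{i,j\in I}$ be a generalized Cartan matrix with $I$ finite, and put $a_{ij}=-c_{ij}$ for $i\neq j$. Let $Q_+=\bigoplus_i\mathbb{N}\al_i$ and $\langle h_i,\al_j\rangle=c_{ij}$. For a $Q_+$-graded algebra $D$, we write $|x|$ for the degree of $x$ and $D_+$ for the sum of the components of non-zero degree. For $J\subset I$, $D_J$ is the sum of the components with degree supported on $J$, and $p_J:D\ra D_J$ is the projection. We abbreviate $\{i\}$ to $i$.
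\par
As in \cite{Kum02}, Kac-Moody algebras are defined by the Serre relations. Thus $\n$ is the Lie algebra over $\Q$ with generators $f_i$ of degree $\al_i$ and relations $(\ad f_i)^{a_{ij}+1}f_j=0$. We set $d(\nu)=\dim U(\n)_\nu$.
\par
Let $R$ be a non-zero commutative ring and $\bq=(q_{ij})$ a matrix of units of $R$. Put $q_i=q_{ii}$, and let $\chi$ be the bicharacter with $\chi(\al_i,\al_j)=q_{ij}$.

\begin{definition}
The matrix $\bq$ is of type $C$ if it satisfies (\ref{Eq:Cartan}). We let $\Gamma$ be the abelian group with generators $q_{ij}$ and relations (\ref{Eq:Cartan}), and $\A=\Z[\Gamma]$.
\end{definition}

A matrix of type $C$ is the same thing as a ring morphism $\A\ra R$. For $J\subset I$, the ring $\A(J)$ attached to the submatrix indexed by $J$ maps to $\A$, in general not injectively.

\begin{lemma}\label{Lem:Gamma}
If $|I|\leq2$, the non-zero elements of $\Z[q_i^{\pm1}]$ are not zero divisors in $\A$. If $C$ is indecomposable and non-symmetrizable, every $q_i$ has finite order in $\Gamma$.
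\end{lemma}

\begin{proof}
The values on the $q_i$ of the morphisms $\Gamma\ra\Q$ are the families $(d_i)$ with $d_ic_{ij}=d_jc_{ji}$. In the second case all such families vanish. In the first case there is a positive one, so $q_i$ has infinite order and $\A$ is free over $\Z[q_i^{\pm1}]$.
\end{proof}

\subsection{Quantizations}
For $n\in\Z$ and $t\in\mathbb{N}$, put $(n)_q=\frac{1-q^n}{1-q}$ and $\binom nt_q=\frac{(n)_q\cdots(n-t+1)_q}{(t)_q!}\in\Z[q^{\pm1}]$. Let $T$ be the $R$-algebra with generators $F_i^{(n)}$ of degree $n\al_i$ and relations
$$F_i^{(0)}=1,\qquad F_i^{(r)}F_i^{(s)}=\binom{r+s}{r}_{q_i}F_i^{(r+s)}.$$
We write $F_i=F_i^{(1)}$, and $F_i^{(n)}=0$ for $n<0$. The monomials $F_{i_1}^{(n_1)}\cdots F_{i_r}^{(n_r)}$ with $n_k>0$ and $i_k\neq i_{k+1}$ form a basis. Give $T\ts T$ the product $(x\ts y)(x'\ts y')=\chi(|y|,|x'|)xx'\ts yy'$. Then $T$ is a braided bialgebra with $\Delta(F_i^{(n)})=\sum_{r+s=n}F_i^{(r)}\ts F_i^{(s)}$.

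\begin{definition}\label{Def:quant}
A quantization of $U(\n)$ with braiding matrix $\bq$ is a quotient $D$ of $T$ by a graded biideal such that each $D_\nu$ is a free $R$-module of rank $d(\nu)$.
\end{definition}

The algebra $T$ comes by base change from the \emph{generic case}, in which $R$ is the Laurent polynomial ring over $\Z$ in independent variables $q_{ij}$. In that case $T$ is a lattice in the tensor algebra on the $F_i$ over the fraction field. The identities of the next subsection are standard there, and hence hold for all $R$ and $\bq$.

\subsection{Higher order Serre relations}
For homogeneous $x\in T$, set
$$\ad_i^{(n)}(x)=\sum_{r+s=n}(-1)^sq_i^{\binom s2}\chi(s\al_i,|x|)F_i^{(r)}xF_i^{(s)}.$$
The operators $\ad_i^{(n)}$ multiply like the $F_i^{(n)}$, and
\begin{align}
\ad_i^{(n)}(xy)&=\sum_{r+s=n}\chi(s\al_i,|x|)\ad_i^{(r)}(x)\ad_i^{(s)}(y),\label{Eq:ad1}\\
F_i^{(n)}x&=\sum_{r+s=n}\chi(s\al_i,|x|)\ad_i^{(r)}(x)F_i^{(s)}.\label{Eq:ad2}
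\end{align}
Let $F_i\ts\p_i^L(x)$ and $\p_i^R(x)\ts F_i$ be the components of $\Delta(x)$ in $T_{\al_i}\ts T$ and $T\ts T_{\al_i}$. For $j\neq i$ and $m\geq1$, the elements $S_{ij}^{m,n}=\ad_i^{(n)}(F_j^{(m)})$ satisfy
\begin{equation}\label{Eq:dS}
(\id\ts p_i)\Delta(S_{ij}^{m,n})=S_{ij}^{m,n}\ts1,\qquad \p_i^L(S_{ij}^{m,n})=\bigl(1-q_i^{n-1}(q_{ij}q_{ji})^m\bigr)S_{ij}^{m,n-1}.
\end{equation}

\begin{definition}[compare \cite{Lus93}, Chapter 7]
Let $\fJ_i$ be the ideal of $T$ generated by the $S_{ij}^{m,n}$ with $j\neq i$ and $n>ma_{ij}$, and let $\fJ=\sum_i\fJ_i$. For $\bq$ of type $C$ we set $U_\bq^-=T/\fJ$.
\end{definition}

For a quotient $D$ of $T$, let $D[i]$ be the subalgebra generated by all $S_{ij}^{m,n}$ with $j\neq i$.

\begin{lemma}\label{Lem:coinv}
Let $D$ be the quotient of $T$ by a graded biideal meeting $T_i$ trivially. Then the multiplication $D[i]\ts T_i\ra D$ is bijective.
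\end{lemma}

\begin{proof}
It is onto by (\ref{Eq:ad1}) and (\ref{Eq:ad2}). The algebra morphism $(\id\ts p_i)\Delta$ sends $z\in D[i]$ to $z\ts1$. Applying it to a relation $\sum_{n\leq N}z_nF_i^{(n)}=0$ with $z_n\in D[i]$, and taking the coefficient of $F_i^{(N)}$ in the second factor, we get $z_N=0$.
\end{proof}

For fixed $\nu$ and large $n$ we have $T[i]_{\nu+n\al_i}\subset\fJ_i$. Hence, for every $y\in T$ and $c\geq0$,
\begin{equation}\label{Eq:nilp}
F_i^{(a)}y\in\fJ_i+\sum_{n>c}TF_i^{(n)}\quad\text{for all large }a.
\end{equation}

\subsection{Differential operators}
Let $i\in I$ and $\la\in\Z$. In the generic case, define an operator on the tensor algebra by $E_{i,\la}(1)=0$ and
$$E_{i,\la}(F_jy)=q_{ji}F_jE_{i,\la}(y)+\delta_{ij}\bigl(\langle h_i,|y|\rangle-\la\bigr)_{q_i}\,y,$$
and put $E_{i,\la}^{(a)}=E_{i,\la}^a/(a)_{q_i}!$.

\begin{lemma}\label{Lem:E}
The operators $E_{i,\la}^{(a)}$ preserve $T$, so they are defined for all $R$ and $\bq$. With $\mu=\la-\langle h_i,|y|\rangle$, they satisfy
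\begin{align}
E_{i,\la}^{(t)}(F_i^{(n)})&=\binom{n-1-\la}{t}_{q_i}F_i^{(n-t)},\label{Eq:E1}\\
E_{i,\la}^{(a)}(xy)&=\sum_{s+t=a}\chi(|x|-t\al_i,s\al_i)\,E_{i,\mu+s}^{(t)}(x)\,E_{i,\la}^{(s)}(y).\label{Eq:E2}
\end{align}
If $\bq$ is of type $C$, then moreover
\begin{align}
(1-q_i)E_{i,\la}(x)&=\p_i^L(x)-q_i^{-\la}\chi(|x|-\al_i,\al_i)\p_i^R(x),\label{Eq:E3}\\
E_{i,\la}^{(t)}(S_{ij}^{m,n})&=\binom{n-1-ma_{ij}}{t}_{q_i}S_{ij}^{m,n-t}.\label{Eq:E4}
\end{align}
\end{lemma}

\begin{proof}
We work in the generic case. Formula (\ref{Eq:E1}) follows by induction from the identity
$$(n)_q(n-1-\la)_q=q(n-1)_q(n-2-\la)_q+(2n-2-\la)_q.$$
Induction on $a$ gives
$$E_{i,\la}^{(a)}(F_jy)=q_{ji}^aF_jE_{i,\la}^{(a)}(y)+\delta_{ij}(1-a-\mu)_{q_i}E_{i,\la}^{(a-1)}(y),$$
which is (\ref{Eq:E2}) for $x=F_j$. If (\ref{Eq:E2}) holds for $x'$ and $x''$, for all $y$ and $\la$, then it holds for $x'x''$, as both sides expand to the same triple sum. So (\ref{Eq:E2}) always holds. Together with (\ref{Eq:E1}) it shows that $T$ is preserved.
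\par
For the last two formulas, impose only the relations $q_{ji}=q_i^{c_{ij}}q_{ij}^{-1}$ for our fixed $i$. The base ring is still a Laurent polynomial ring, and it maps to $\A$. Both sides of (\ref{Eq:E3}) then satisfy the same recursion in $x=F_jy$, and (\ref{Eq:E4}) follows from (\ref{Eq:E3}) and (\ref{Eq:dS}).
\end{proof}

By (\ref{Eq:E1}) and (\ref{Eq:E2}), for $\la\geq0$ the left ideal $\sum_{n>\la}TF_i^{(n)}$ is stable under the $E_{i,\la}^{(a)}$, and under all $E_{j,\mu}^{(a)}$ with $j\neq i$.

\begin{lemma}\label{Lem:neg}
Let $N\subset T$ be an $R$-submodule stable under the $E_{i,\la}^{(a)}$, $a\geq0$. Let $y$ be homogeneous with $\langle h_i,|y|\rangle>\la$ and $F_i^{(a)}y\in N$ for all large $a$. Then
$$y\in N+\sum_{s\geq1}R\,F_i^{(s)}E_{i,\la}^{(s)}(y).$$
\end{lemma}

\begin{proof}
Put $k=\langle h_i,|y|\rangle-\la\geq1$. Expanding $E_{i,\la}^{(a)}(F_i^{(a)}y)$ by (\ref{Eq:E2}) and (\ref{Eq:E1}), we see that $\binom{a+k-1}{a}_{q_i}y$ lies in the right hand side for all large $a$. These coefficients generate the unit ideal. This is clear for $k=1$, and follows by induction from $\binom{a+k-1}{a}_q-\binom{a+k-2}{a-1}_q=q^a\binom{a+k-2}{a}_q$.
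\end{proof}

\section{Quiver Hecke algebras}\label{Sec:KLR}

From here until Theorem \ref{Thm:main}, the base ring is $\A$.

\subsection{Definition and grading}
Order $I$ totally. Put $Q_{ii}=0$, and $Q_{ij}=1$ if $c_{ij}=0$. If $i<j$ and $c_{ij}\neq0$, put $Q_{ij}(u,v)=Q_{ji}(v,u)=u^{a_{ij}}-v^{a_{ji}}$.

\begin{definition}[\cite{Rou08}, Section 3.2]
For $\nu\in Q_+$ of height $n$, $H_\nu$ is the $\mathbb{C}$-algebra generated by orthogonal idempotents $e(\bi)$ of sum $1$, indexed by the words $\bi=i_1\cdots i_n$ of degree $\nu$, and by $x_1,\dots,x_n$, $\tau_1,\dots,\tau_{n-1}$. The $x_k$ commute with each other and with the $e(\bi)$. With $s_k=(k,k+1)$, the other relations are
\begin{gather*}
\tau_ke(\bi)=e(s_k\bi)\tau_k,\quad \tau_k\tau_l=\tau_l\tau_k\ \ (|k-l|>1),\quad \tau_k^2e(\bi)=Q_{i_ki_{k+1}}(x_k,x_{k+1})e(\bi),\\
(\tau_kx_l-x_{s_k(l)}\tau_k)e(\bi)=\delta_{i_k,i_{k+1}}(\delta_{l,k+1}-\delta_{l,k})e(\bi),\\
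(\tau_{k+1}\tau_k\tau_{k+1}-\tau_k\tau_{k+1}\tau_k)e(\bi)=\delta_{i_k,i_{k+2}}\frac{Q_{i_ki_{k+1}}(x_{k+2},x_{k+1})-Q_{i_ki_{k+1}}(x_k,x_{k+1})}{x_{k+2}-x_k}e(\bi).
\end{gather*}
\end{definition}

We use two known facts, neither of which involves symmetrizability.

\begin{proposition}[\cite{Rou08}, Theorem 3.7; \cite{Rou12}, Sections 2.2 and 3.2]\label{Prop:Rou}
\begin{enumerate}
\item Choose a reduced expression of each $w\in\mathfrak{S}_n$, and let $\tau_w$ be the corresponding product. The elements $\tau_wx_1^{k_1}\cdots x_n^{k_n}e(\bi)$ form a basis of $H_\nu$.
\item $H_{n\al_i}$ is a matrix algebra of size $n!$ over the symmetric polynomials in the $x_k$. If $w_0$ is the longest element, $\tau_{w_0}$ generates the unit ideal, and $\tau_{w_0}f\tau_{w_0}=\p_{w_0}(f)\tau_{w_0}$ for a polynomial $f$. The Demazure operator $\p_{w_0}$ sends $x_2x_3^2\cdots x_n^{n-1}$ to $1$ and polynomials of smaller degree to $0$.
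\end{enumerate}
\end{proposition}

We grade $H_\nu$ by the multiplicative group $\Gamma$:
$$\deg e(\bi)=1,\qquad\deg e(\bi)x_k=q_{i_k}^{-1},\qquad\deg e(\bi)\tau_k=q_{i_ki_{k+1}}.$$
The relations are homogeneous by (\ref{Eq:Cartan}). Multigradings in the symmetrizable case appear in \cite{KL11}.
\par
All modules are finite dimensional, with the $x_k$ acting nilpotently. The words of a module $M$ are the $\bi$ with $e(\bi)M\neq0$. Concatenation gives a non-unital embedding $H_\mu\ts H_\nu\ra H_{\mu+\nu}$, with exact restriction and induction functors. We write $M\circ N$ for the module induced from $M\boxtimes N$. By Proposition \ref{Prop:Rou},
\begin{equation}\label{Eq:shuffle}
M\circ N=\bigoplus_{w\text{ a shuffle}}\tau_w\ts(M\boxtimes N).
\end{equation}
Let $L_i$ be the one dimensional $H_{\al_i}$-module in degree $1\in\Gamma$. Then $L_i^n=L_i\circ\cdots\circ L_i$ has graded dimension $(n)_{q_i}!$, and it is the only simple $H_{n\al_i}$-module.

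\subsection{Simple modules}
Let $\B=\bigsqcup_\nu\B_\nu$ index the isomorphism classes of ungraded simple modules $L_b$ of the algebras $H_\nu$. Let $e_{i,n}$ be the sum of the $e(\bi)$ with $\bi$ beginning with $i^n$, and let $\ve_i(b)$ be the largest $n$ such that $e_{i,n}L_b\neq0$. The next lemma goes back to Grojnowski-Vazirani and Kleshchev (see \cite{Kle05}, Chapter 5, and \cite{KL09}, Section 3.2). We give the proof because we have no $\Z$-grading.

\begin{lemma}\label{Lem:string}
If $\ve_i(b)=0$, then $L_i^n\circ L_b$ has a unique simple quotient $L_{b'}$, and $e_{i,n}L_{b'}\cong L_i^n\boxtimes L_b$. The map $b\mapsto b'$ is a bijection from $\{\ve_i=0\}$ to $\{\ve_i=n\}$. Every simple module admits a $\Gamma$-grading.
\end{lemma}

\begin{proof}
Let $M=L_i^n\circ L_b$. No word of $L_b$ begins with $i$, so (\ref{Eq:shuffle}) gives $e_{i,n+1}M=0$ and $e_{i,n}M=L_i^n\boxtimes L_b$. The latter is simple and generates $M$. A submodule of $M$ is therefore proper if and only if it is killed by $e_{i,n}$. This proves the first assertion and the injectivity. Conversely, let $\ve_i(b')=n$ and choose a simple submodule $L_i^n\boxtimes L_b$ of $e_{i,n}L_{b'}$. Then $\ve_i(b)=0$, and $L_{b'}$ is a quotient of $L_i^n\circ L_b$ by adjunction.
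\par
If $L_b$ is graded, so is the largest submodule of $M$ killed by $e_{i,n}$, and hence so is $L_{b'}$. Every $b'$ of non-zero degree has $\ve_i(b')>0$ for some $i$, so the last assertion follows by induction on the height.
\end{proof}

We write $b'=\tf_i^nb$. This defines an injection $\tf_i:\B\ra\B$. Let $\te_i$ be its inverse, with $\te_ib=0$ when $\ve_i(b)=0$. Working at the right end of words, we get $\ve_i^*$, $\tf_i^*$ and $\te_i^*$ in the same way.

\subsection{The bialgebra $\K$}
Fix a grading on each $L_b$. The space of all module maps between two graded modules is graded. Hence every non-zero graded module contains a shift of some $L_b$, and by Schur's lemma distinct shifts of $L_b$ are not isomorphic as graded modules. The Grothendieck group $G_\nu$ of graded $H_\nu$-modules is thus a free $\A$-module with basis $[L_b]$, $b\in\B_\nu$. Likewise, that of $H_\mu\ts H_\nu$ is $G_\mu\ts_\A G_\nu$.

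\begin{definition}
Let $\K=\bigoplus_\nu\operatorname{Hom}_\A(G_\nu,\A)$, with product transposed from restriction and coproduct transposed from induction. We identify $\B$ with the basis dual to the $[L_b]$.
\end{definition}

The elements of this basis are well defined up to factors in $\Gamma$, and all structure constants lie in $\mathbb{N}[\Gamma]$. The algebra $H_\nu$ only depends on the submatrix of $C$ indexed by the support of $\nu$. Applying Lemma \ref{Lem:string} to submatrices, we obtain:
\begin{equation}\label{Eq:basechange}
\text{$\K_J$ comes from the submatrix indexed by $J$ by the base change $\A(J)\ra\A$.}
\end{equation}
Let $F_i^{(n)}\in\K$ be dual to $[L_i^n]$. Then $F_i^n=(n)_{q_i}!\,F_i^{(n)}$. As $\A(i)=\Z[q_i^{\pm1}]$ is a domain, (\ref{Eq:basechange}) shows that these elements satisfy the relations of $T$. We get an algebra morphism $\pi:T\ra\K$. Let $\K^{i,n}$ be the span of the $b$ with $\ve_i(b)\geq n$.

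\begin{proposition}\label{Prop:K}
\begin{enumerate}
\item We have $\K^{i,n}=\sum_{m\geq n}F_i^{(m)}\K$. If $\ve_i(b)=a$, then for some $\gamma\in\Gamma$,
\begin{equation}\label{Eq:lead}
F_i^{(n)}b\in\gamma\binom{a+n}{n}_{q_i}\tf_i^nb+\K^{i,a+n+1}.
\end{equation}
The same holds for right multiplication, with $\ve_i^*$ and $\tf_i^*$.
\item The morphism $\pi$ is onto and commutes with the coproducts.
\item $\K$ has a ring involution with $\overline{q_{ij}}=q_{ji}^{-1}$ and $\overline{F_i^{(n)}}=q_i^{\binom n2}F_i^{(n)}$. It satisfies $\overline b\in\Gamma b$ for $b\in\B$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) The coefficient of $b'$ in $F_i^{(n)}b$ is the graded multiplicity of $L_i^n\boxtimes L_b$ in $e_{i,n}L_{b'}$. So $F_i^{(n)}\K\subset\K^{i,n}$, and Lemma \ref{Lem:string} gives (\ref{Eq:lead}) for $a=0$. By triangularity, the $F_i^{(m)}b$ with $m\geq n$ and $\ve_i(b)=0$ form a basis of $\K^{i,n}$. The general case of (\ref{Eq:lead}) follows.
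\par
(2) Surjectivity follows from (1) by induction on the height. For the coproduct we use the Mackey filtration, as in \cite{KL09}, Section 2.6. Fix $i_1,\dots,i_r$. For $\mathbf n\in\mathbb{N}^r$ put
$$F^{\mathbf n}=F_{i_1}^{(n_1)}\cdots F_{i_r}^{(n_r)},\qquad e_{\mathbf n}=e(i_1^{n_1}\cdots i_r^{n_r}),\qquad H_{\mathbf n}=\textstyle\bigotimes_kH_{n_k\al_{i_k}}.$$
The value $\langle F^{\mathbf n},M\rangle$ of $\pi(F^{\mathbf n})$ on $[M]$ is the graded multiplicity in $e_{\mathbf n}M$ of the unique simple $H_{\mathbf n}$-module. If $\mathbf n=\mathbf a+\mathbf b$, let $w_{\mathbf a}$ be the shuffle which fills the $k$-th block with $a_k$ letters of the first word followed by $b_k$ letters of the second. Every shuffle is uniquely of the form $w'w_{\mathbf a}$, with $w'$ a product of $(a_k,b_k)$-shuffles inside the blocks, and the lengths add. Filter $e_{\mathbf n}(M\circ N)$ by the submodules
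$$\sum_{\ell(w_{\mathbf a})\leq l}H_{\mathbf n}\tau_{w_{\mathbf a}}\ts(e_{\mathbf a}M\boxtimes e_{\mathbf b}N),\qquad l\geq0.$$
By the defining relations, the generators of $H_{\mathbf a}\ts H_{\mathbf b}$ move through $\tau_{w_{\mathbf a}}$ up to terms with fewer than $\ell(w_{\mathbf a})$ factors $\tau_k$. So the associated graded module is a quotient of the sum of the $H_{\mathbf n}$-modules induced from the $e_{\mathbf a}M\boxtimes e_{\mathbf b}N$, shifted by $\deg e_{\mathbf n}\tau_{w_{\mathbf a}}$. It equals this sum, by (\ref{Eq:shuffle}) and a count of dimensions. Since $L_i^a\circ L_i^b=L_i^{a+b}$, we obtain
$$\langle F^{\mathbf n},M\circ N\rangle=\sum_{\mathbf a+\mathbf b=\mathbf n}\Bigl(\prod_{k<l}q_{i_ki_l}^{b_ka_l}\Bigr)\langle F^{\mathbf a},M\rangle\langle F^{\mathbf b},N\rangle,$$
which is the formula for $\Delta(F^{\mathbf n})$.
\par
(3) The anti-involution of $H_\nu$ fixing the generators sends degree $\gamma$ to degree $\overline\gamma^{\,-1}$. It makes the dual space of $M$ a graded module $M^\vee$, with $(M^\vee)_\gamma=(M_{\overline\gamma})^*$. This duality commutes with restriction, so $\langle\overline z,M\rangle=\overline{\langle z,M^\vee\rangle}$ defines a ring involution. Its value on $F_i^{(n)}$ is computed over $\A(i)$. Finally $L_b^\vee\cong L_b$ as ungraded modules, by Lemma \ref{Lem:string} and induction on the height.
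\end{proof}

\section{Reduction to rank two}\label{Sec:rank2}

Let $\fI=\ker\pi$. It is a biideal, so $\K$ is a braided bialgebra.

\subsection{A generating set of $\fI$}

\begin{lemma}\label{Lem:free}
For $J\subset I$, the $b$ with $\ve_j(b)=0$ for all $j\in J$ form a basis of $\K$ as a left $\K_J$-module.
\end{lemma}

\begin{proof}
By Proposition \ref{Prop:K}, their images form a basis of $\K/(\K_J)_+\K$. So they generate $\K$ over $\K_J$. Let $p$ be the projection on this quotient. For $z\in\K_J$, the map $(p_J\ts p)\Delta$ sends $zb$ to $z\ts p(b)$ plus terms whose second factor has smaller height. This gives the linear independence.
\end{proof}

For $J=\{i,j\}$ with $i\neq j$, let $X_{ij}=\K_J\cap\K^{i,1}\cap\K^{j,1}$. It is a right ideal of $\K_J$ spanned by a subset of $\B$. By Lemma \ref{Lem:free},
\begin{equation}\label{Eq:X}
\K^{i,1}\cap\K^{j,1}=X_{ij}\K.
\end{equation}
A homogeneous $u\in X_{ij}$ has a lift $u'\in(T_i)_+T_J$ and a lift $u''\in(T_j)_+T_J$. Put $r_u=u'-u''\in\fI\cap T_J$.

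\begin{proposition}\label{Prop:rank2}
For each pair $\{i,j\}$, choose homogeneous generators of the right ideal $X_{ij}$. Then the corresponding elements $r_u$ generate the ideal $\fI$.
\end{proposition}

\begin{proof}
We have $T_+=\bigoplus_i(T_i)_+T$. Write a homogeneous $r\in\fI$ as $\sum_ir_i$ accordingly. The elements $\pi(r_i)\in\K^{i,1}$ have sum zero, and each $\K^{i,1}$ is spanned by a subset of $\B$. So the family $(\pi(r_i))_i$ is a linear combination of families with some $b\in\K^{i,1}\cap\K^{j,1}$ in place $i$, $-b$ in place $j$ and $0$ elsewhere. By (\ref{Eq:X}), each of these is the family attached to an element of $\sum_ur_uT$. Subtracting such elements from $r$, we may assume that $\pi(r_i)=0$ for all $i$. As $\K$ is a free left $T_i$-module, $\fI\cap(T_i)_+T=(T_i)_+\fI$. Hence $r\in T_+\fI$, and we conclude by induction on the height.
\end{proof}

\subsection{Two properties of $\fI$}

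\begin{proposition}\label{Prop:stable}
The ideal $\fI$ contains $\fJ$ and is stable under all the operators $E_{i,\la}^{(a)}$.
\end{proposition}

\begin{proof}
Let $n>a_{ij}$ and $\nu=n\al_i+\al_j$. Suppose that $b\in\B_\nu$ has $\ve_i^*(b)=0$. The only word of $L_b$ is then $i^nj$. So $\tau_n$ acts by zero, and therefore so does
$$f=x_2x_3^2\cdots x_{n-1}^{n-2}\,x_n^{n-1-a_{ij}}Q_{ij}(x_n,x_{n+1}).$$
For the longest element $w_0$ of $\mathfrak{S}_n$, Proposition \ref{Prop:Rou} gives $\tau_{w_0}f\tau_{w_0}=\pm\tau_{w_0}$, and then $L_b=0$, which is absurd. Thus $\K_\nu\subset\K(T_i)_+$, and Lemma \ref{Lem:coinv} gives $\pi(S_{ij}^{1,n})=0$.
\par
Suppose now that $|I|\leq2$. As $\K$ is free, Lemma \ref{Lem:Gamma} allows us to cancel $1-q_i$ and quantum factorials. If $n>ma_{ij}$, then $(m)_{q_j}!\,S_{ij}^{m,n}=\ad_i^{(n)}(F_j^m)$ lies in $\fI$ by (\ref{Eq:ad1}) and the case $m=1$. So $\fJ\subset\fI$. The biideal $\fI$ is stable under $\p_i^L$ and $\p_i^R$, hence under the $E_{i,\la}^{(a)}$ by (\ref{Eq:E3}).
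\par
In general, (\ref{Eq:basechange}) and the freeness of $\K$ show that $\fI\cap T_J$ comes by base change from the submatrix indexed by $J$. So $\fJ\subset\fI$, and $\fI\cap T_J$ is stable under all $E_{i,\la}^{(a)}$ when $|J|=2$; this is trivial for $i\notin J$. These subspaces generate $\fI$ by Proposition \ref{Prop:rank2}, and (\ref{Eq:E2}) completes the proof.
\end{proof}

\section{The crystal of $\K$}\label{Sec:crystal}

Put $\wt b=-|b|$ and $\vp_i(b)=\ve_i(b)-\langle h_i,|b|\rangle$. With $\te_i$ and $\tf_i$, this makes $\B$ a crystal.

\begin{theorem}\label{Thm:crystal}
The crystal $\B$ is isomorphic to the crystal $B(\infty)$ of the path model.
\end{theorem}

We use the characterization of Kashiwara and Saito \cite{KS97}, in the form given in \cite{JL}, Section 3.3, for arbitrary $C$. Let $B_i=\{b_i(-n)\mid n\geq0\}$ be the elementary crystal. Then $B(\infty)$ is the unique crystal with weights in $-Q_+$ and with an element $1$ of weight $0$ such that every $b\neq1$ has some $\te_ib\neq0$, and such that for each $i$ there is a strict embedding $B(\infty)\ra B(\infty)\ts B_i$ sending $1$ to $1\ts b_i(0)$. Only the last property requires a proof for $\B$.
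\par
Following \cite{LV} and \cite{TW}, we consider the integer $\kappa_i(b)=\vp_i(b)+\ve_i^*(b)$.

\begin{lemma}\label{Lem:jump}
Let $b\in\B$ and $i,j\in I$.
\begin{enumerate}
\item $\kappa_i(b)\geq0$.
\item If $\kappa_i(b)=0$, then $\tf_ib=\tf_i^*b$.
\item If $j\neq i$ or $\kappa_i(b)\geq1$, then $\ve_i^*(\tf_jb)=\ve_i^*(b)$ and $\ve_j(\tf_i^*b)=\ve_j(b)$.
\item If $j\neq i$ or $\kappa_i(b)\geq2$, then $\tf_j\tf_i^*b=\tf_i^*\tf_jb$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $j\neq i$, and write $b=(\tf_i^*)^nb_0$ with $\ve_i^*(b_0)=0$. By Lemma \ref{Lem:string}, the words of $L_b$ are shuffles of words of $L_{b_0}$ with $i^n$, and all concatenations occur. So $\ve_j(b)=\ve_j(b_0)$. With the symmetric statement, this proves (3) for $j\neq i$.
\par
For the rest we work in $U=\Q\ts_\A\K$, where all $q_{kl}$ are sent to $1$. By Proposition \ref{Prop:K}, $F_i^aU$ and $UF_i^c$ are spanned by the basis elements with $\ve_i\geq a$ and with $\ve_i^*\geq c$ respectively. By Proposition \ref{Prop:stable}, the $E_{i,\la}$ act on $U$. So does the derivation $\p=\p_i^L$. Put $a=\ve_i(b)$ and $c=\ve_i^*(b)$.
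\par
(1) The operators $-E_{i,c}$ and $F_i$ make $U/UF_i^{c+1}$ an $\mathfrak{sl}_2$-module, which is integrable by (\ref{Eq:nilp}). In it, $b$ has weight $\kappa_i(b)-a$. In an integrable module, a vector of weight $-k<0$ lies in the image of $F_i^k$. So $\kappa_i(b)<0$ would give $b\in F_i^{a+1}U+UF_i^{c+1}$, which is false.
\par
(2) and (3). If $a\geq1$, we can write $b=F_i^{(a)}z$ with $z\equiv\te_i^ab$ modulo $F_iU$. Then (\ref{Eq:E1}) and (\ref{Eq:E2}) give
\begin{equation}\label{Eq:cong}
E_{i,c-1}(b)\in UF_i^c,\qquad E_{i,c-1}(b)\equiv-\kappa_i(b)\,\te_ib\ \text{ and }\ \p b\equiv\te_ib\pmod{F_i^aU}.
\end{equation}
In the same way $\p b\equiv\te_i^*b$ modulo $UF_i^c$ if $c\geq1$.
\par
Let $b'=\tf_ib$ and $\delta=\ve_i^*(b')-\ve_i^*(b)$, so that $\kappa_i(b')=\kappa_i(b)-1+\delta$. We have $\delta\geq0$, because $b'$ occurs in $F_ib\in UF_i^c$. Suppose $\delta>0$. The first two statements of (\ref{Eq:cong}), applied to $b'$, force $\kappa_i(b')=0$, and so $\kappa_i(b)=0$. Moreover $b$ occurs in $\p b'$ and has a smaller $\ve_i^*$ than $b'$, so $b=\te_i^*b'$. If on the contrary $\delta=0$, then $\kappa_i(b)\geq1$ by (1). This proves (2) and the first half of (3).
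\par
Similarly $\ve_i(\tf_i^*b)\geq\ve_i(b)$, and strict inequality gives $\tf_i^*b=\tf_ib$ by the same use of $\p$. In that case $\delta=1$ and $\kappa_i(b)=0$. This completes (3).
\par
(4) Put $a'=\ve_j(b)$. By (3), both $\tf_j\tf_i^*b$ and $\tf_i^*\tf_jb$ have $\ve_j=a'+1$ and $\ve_i^*=c+1$. By (\ref{Eq:lead}), both are congruent to $F_jbF_i/((a'+1)(c+1))$ modulo $F_j^{a'+2}U+UF_i^{c+2}$. So they are equal.
\end{proof}

\begin{proof}[Proof of theorem]
Write $b=(\tf_i^*)^nb_0$ with $\ve_i^*(b_0)=0$, and set $\Psi_i(b)=b_0\ts b_i(-n)$. This map is injective. By Lemma \ref{Lem:jump} and induction on $n$, we have $\kappa_i(b)=\max(0,\vp_i(b_0)-n)$ and
\begin{equation}\label{Eq:eps}
\ve_i(b)=\ve_i(b_0)+\max(0,n-\vp_i(b_0)),\qquad\ve_j(b)=\ve_j(b_0)\quad(j\neq i).
\end{equation}
So $\Psi_i$ preserves $\wt$, all $\ve_j$ and all $\vp_j$. If $j\neq i$ or $\vp_i(b_0)>n$, then (3) and (4) give $\Psi_i(\tf_jb)=\tf_jb_0\ts b_i(-n)$. If $\vp_i(b_0)\leq n$, then (2) gives $\Psi_i(\tf_ib)=b_0\ts b_i(-n-1)$. This is the tensor product rule, so $\Psi_i$ commutes with all $\tf_j$, and hence with $\te_j$ wherever $\ve_j>0$. If $\ve_j(b)=0$, then by (\ref{Eq:eps}) the operator $\te_j$ acts on the first factor of $\Psi_i(b)$ and kills it. Thus $\Psi_i$ is strict.
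\end{proof}

\section{Defining ideal and specialization}\label{Sec:ideal}

\subsection{The defining ideal}

\begin{theorem}\label{Thm:ideal}
We have $\fI=\fJ$. In other words, $\K=U_\bq^-$ over $\A$.
\end{theorem}

\begin{proof}
We know that $\fJ\subset\fI$. By Proposition \ref{Prop:rank2} and base change, we may assume that $|I|=2$. Let $r\in\fI_\nu$, and assume that $\fI$ and $\fJ$ agree in smaller heights. There are two cases.
\par
(1) Suppose that $\langle h_i,\nu\rangle>0$ for some $i$. The ideal $\fJ_i$ is stable under all $E_{i,\la}^{(a)}$: this follows from (\ref{Eq:E2}) and (\ref{Eq:E4}), since for $n>ma_{ij}$ the coefficient in (\ref{Eq:E4}) vanishes unless $n-t>ma_{ij}$. So $N=\fJ_i+T(T_i)_+$ is stable under the $E_{i,0}^{(a)}$. By (\ref{Eq:nilp}), Lemma \ref{Lem:neg} applies to $y=r$ and $\la=0$. For $s\geq1$, the element $E_{i,0}^{(s)}(r)$ lies in $\fI$ by Proposition \ref{Prop:stable}, hence in $\fJ$ by induction. Modulo $\fJ$ we may therefore assume that $r\in\fI\cap T(T_i)_+$. This intersection is $\fI(T_i)_+$, because $\K$ is a free right $T_i$-module. So $r\in\fJ$.
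\par
(2) Suppose that $\langle h_i,\nu\rangle\leq0$ for both indices, and let $X=X_{ij}$. We claim that $X_\nu\subset X\K_+$. Every basis element $b\in X_\nu$ has $n=\ve_i^*(b)>0$ for some $i$. We fix $i$ and use descending induction on $n$. The element $b_0=(\te_i^*)^nb$ satisfies
$$\vp_i(b_0)=\ve_i(b_0)-\langle h_i,\nu\rangle+2n\geq n.$$
By (\ref{Eq:eps}), $b_0$ and $b$ have the same $\ve_i$ and $\ve_j$, so $b_0\in X$. Hence $b_0F_i^{(n)}\in X\K_+\subset X$. By (\ref{Eq:lead}), this product is $\gamma b$, with $\gamma\in\Gamma$, plus a combination of basis elements with larger $\ve_i^*$. These lie in $X$, since $X$ is spanned by a subset of $\B$. The claim follows.
\par
Thus $X$ has a generating set with no element of degree $\nu$. By Proposition \ref{Prop:rank2}, $r$ lies in the ideal generated by elements of $\fI$ of smaller height. So $r\in\fJ$.
\end{proof}

\subsection{Existence and uniqueness}

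\begin{theorem}\label{Thm:main}
Let $C$ be any generalized Cartan matrix, $R$ a non-zero commutative ring and $\bq$ a matrix of units of $R$.
\begin{enumerate}
\item A quantization of $U(\n)$ with braiding matrix $\bq$ exists if and only if $\bq$ is of type $C$. It is then unique, and equal to $U_\bq^-$.
\item In that case $U_\bq^-=R\ts_\A\K$. It has a basis indexed by $B(\infty)$ which satisfies (\ref{Eq:lead}), and in which the structure constants of the product and of the coproduct lie in the image of $\mathbb{N}[\Gamma]$.
\end{enumerate}
\end{theorem}

\begin{proof}
For $\bq$ of type $C$, (2) follows from Theorems \ref{Thm:crystal} and \ref{Thm:ideal}. If $R=\Q$ and all $q_{ij}=1$, then $T$ is the free algebra, and by (\ref{Eq:ad1}) the ideal $\fJ$ is generated by the usual Serre relations. So $U_\bq^-=U(\n)$ in this case, whence $|\B_\nu|=d(\nu)$. It follows that $U_\bq^-$ is a quantization for every $\bq$ of type $C$.
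\par
Conversely, let $D$ be a quantization with arbitrary braiding matrix $\bq$. Since $d(n\al_i)=1$, Lemma \ref{Lem:coinv} applies. It shows that $D[i]_\nu$ is projective of rank $d(\nu)-d(\nu-\al_i)=\dim U(\n)[i]_\nu$. This rank is $0$ if $\nu=n\al_i+m\al_j$ with $n>ma_{ij}$, so $\fJ$ vanishes in $D$. For $\nu=a_{ij}\al_i+\al_j$ the rank is $1$, so the generator $S_{ij}^{1,a_{ij}}$ of $D[i]_\nu$ has zero annihilator. By (\ref{Eq:dS}), we have in $D$
$$0=\p_i^L(S_{ij}^{1,a_{ij}+1})=(1-q_i^{a_{ij}}q_{ij}q_{ji})S_{ij}^{1,a_{ij}}.$$
Hence $\bq$ is of type $C$. In each degree, $U_\bq^-\ra D$ is a surjection between free modules of the same finite rank, so it is bijective.
\end{proof}

\begin{example}
The counterexample to specialization in \cite{Fang} is the matrix
$$C=\begin{bmatrix}2&-2&-1\\-1&2&-1\\-3&-1&2\end{bmatrix}.$$
Condition (\ref{Eq:Cartan}) requires $q_1^2=q_2=q_3$ and $q_1=q_3^3$. So $(q_1,q_2,q_3)=(\zeta^3,\zeta,\zeta)$ with $\zeta^5=1$, while the $q_{ij}$ with $i<j$ are arbitrary. This matrix has a quantum group over $\Z[\zeta]/(\zeta^5-1)$, which specializes to $U(\n)$. For some other matrices all $q_i$ equal $1$ in $\Gamma$; the theorem then describes the divided power $\Z$-form of $U(\n)$ and its twists.
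\end{example}

\begin{remark}
If $C$ is symmetrizable, Lusztig's integral form is a quantization (\cite{Lus93}, Chapters 14 and 33), so it is presented by the higher order Serre relations. When all $a_{ij}\leq1$, the basis $\B$ is the canonical basis, up to powers of the quantum parameter \cite{VV}, \cite{Rou12}. For other symmetrizable matrices the two bases may differ. We call $\B$ a global basis because of Proposition \ref{Prop:K} (1) and (3). Its dual is a perfect basis in the sense of \cite{BK}.
\end{remark}

\section{The whole quantum group}\label{Sec:modules}

In this section $\bq$ is a matrix of type $C$ over an arbitrary $R$.

\subsection{Triangular decomposition}
Let $\Lambda=\bigoplus_i(\Z\al_i\oplus\Z\varpi_i)$ with $\langle h_i,\varpi_j\rangle=\delta_{ij}$, and write $\mu_i=\langle h_i,\mu\rangle$. Let $U_\bq^+$ be the algebra opposite to $U_{\bq^t}^-$, with generators denoted by $E_i^{(n)}$. We use the modified form, as in \cite{Lus93}, Chapter 23.

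\begin{definition}
The quantum group $\dot U_\bq$ is generated by orthogonal idempotents $1_\mu$, $\mu\in\Lambda$, and elements $E_i^{(n)}1_\mu=1_{\mu+n\al_i}E_i^{(n)}$ and $F_i^{(n)}1_\mu=1_{\mu-n\al_i}F_i^{(n)}$. The relations are those of $U_\bq^\pm$ together with
\begin{align*}
E_i^{(a)}F_j^{(b)}1_\mu&=q_{ji}^{ab}F_j^{(b)}E_i^{(a)}1_\mu\qquad(i\neq j),\\
E_i^{(a)}F_i^{(b)}1_\mu&=\sum_{t\geq0}q_i^{(a-t)(b-t)}\binom{b-a+t-1-\mu_i}{t}_{q_i}F_i^{(b-t)}E_i^{(a-t)}1_\mu.
\end{align*}
\end{definition}

When all $q_{ij}=1$, the Chevalley generators are $-E_i$ and $F_i$. Modules are assumed to be the direct sums of their weight spaces $1_\mu M$. Define characters $k_i,k_i':\Lambda\ra R^\times$ by $k_i(\al_j)=q_{ij}^{-1}$, $k_i(\varpi_j)=1$ and $k_i(\mu)k_i'(\mu)=q_i^{-\mu_i}$. By (\ref{Eq:Cartan}), $k_i'(\al_j)=q_{ji}^{-1}$.

\begin{proposition}\label{Prop:triang}
The multiplication $U_\bq^-\ts U_\bq^+\ra\dot U_\bq1_\mu$ is bijective. The tensor product of two modules is a module under the following action, where $v$ has weight $\mu$:
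\begin{align*}
F_i^{(n)}(v\ts v')&=\sum_{r+s=n}k_i(\mu)^sF_i^{(r)}v\ts F_i^{(s)}v',\\
E_i^{(n)}(v\ts v')&=\sum_{r+s=n}k_i'(\mu+r\al_i)^sE_i^{(r)}v\ts E_i^{(s)}v'.
\end{align*}
\end{proposition}

\begin{proof}
Let $\widetilde U$ be defined like $\dot U_\bq$, but without the Serre relations, and let $T'$ be the copy of $T$ on the $E_i^{(n)}$. This makes sense for any $\bq$. The map $T\ts T'\ra\widetilde U1_\mu$ is onto. In the generic case, over the fraction field, the commutation relations follow from those with $a=b=1$, by the computation of Lemma \ref{Lem:E}. The latter have no overlaps, so the map is bijective by the diamond lemma. It is therefore bijective in the generic case, and in general by base change. The same computation gives, for $x\in T$,
$$E_i^{(a)}x1_\mu=\sum_{s+t=a}\chi(|x|-t\al_i,s\al_i)E_{i,\mu_i+s}^{(t)}(x)E_i^{(s)}1_\mu.$$
By Proposition \ref{Prop:stable} and Theorem \ref{Thm:ideal}, $\bigoplus_\mu\fJ T'1_\mu$ is thus a two-sided ideal. There is an anti-isomorphism which fixes the $1_\mu$ and exchanges $E_i^{(n)}$ with $F_i^{(n)}$ and $\bq$ with $\bq^t$. It gives the same result for the Serre ideal of $T'$. The first assertion follows.
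\par
The relations of $U_\bq^\pm$ hold on a tensor product because $\fJ$ is a biideal, both for $\bq$ and for $\bq^t$. Each commutation relation is an identity in $\dot U_\bq\ts\dot U_\bq$ involving a set $J$ of at most two indices. It suffices to check it over the ring of Laurent polynomials in the $k_j(\mu)$, $j\in J$, with coefficients in $\A(J)$. There Lemma \ref{Lem:Gamma} reduces us to $a=b=1$. The cross terms cancel, and what remains is $(-\mu_i)_{q_i}+q_i^{-\mu_i}(-\mu_i')_{q_i}=(-\mu_i-\mu_i')_{q_i}$, where $\mu'$ is the weight of $v'$.
\end{proof}

\subsection{Weyl modules and their crystals}
By Proposition \ref{Prop:triang}, the Verma module of highest weight $\la$ is $U_\bq^-$, with $E_i^{(a)}$ acting as $E_{i,\la_i}^{(a)}$. For dominant $\la$, the Weyl module is its quotient
$$V(\la)=U_\bq^-\Big/\sum_{i\in I}\sum_{n>\la_i}U_\bq^-F_i^{(n)},$$
with generator $v_\la$. A module is called integrable if each vector is killed by $E_i^{(n)}$ and $F_i^{(n)}$ for large $n$.
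\par
We recall the following properties of the path crystals \cite{Lit95}, \cite{JL}. The crystal $B(\la)$ is a normal highest weight crystal. It embeds in $B(\infty)$ by a map which shifts weights by $-\la$ and commutes with the $\te_i$. Finally,
\begin{equation}\label{Eq:LR}
B(\la)\ts B(\mu)\cong\bigsqcup_{b}B(\la+\wt b),
\end{equation}
where $b$ runs over the elements of $B(\mu)$ such that $\ve_i(b)\leq\la_i$ for all $i$.

\begin{theorem}\label{Thm:modules}
Let $\la$ and $\mu$ be dominant.
\begin{enumerate}
\item $V(\la)$ is the largest integrable quotient of the Verma module. The non-zero vectors $bv_\la$, $b\in\B$, form an $R$-basis, and they are indexed by $B(\la)\subset B(\infty)$. The character of $V(\la)$ is given by the Weyl-Kac formula.
\item $V(\la)\ts V(\mu)$ has an exhaustive increasing filtration by submodules whose successive quotients are the $V(\la+\wt b)$, with $b$ as in (\ref{Eq:LR}).
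\end{enumerate}
\end{theorem}

\begin{proof}
(1) $V(\la)$ is integrable by (\ref{Eq:nilp}). In any integrable quotient, $F_i^{(n)}v_\la=0$ for $n>\la_i$: this follows by induction on $n$ from Lemma \ref{Lem:neg}, with $y=F_i^{(n)}$, and (\ref{Eq:E1}).
\par
By Proposition \ref{Prop:K}, the kernel of $U_\bq^-\ra V(\la)$ is spanned by the complement of
$$\B(\la)=\{b\in\B\mid\ve_i^*(b)\leq\la_i\text{ for all }i\}.$$
By Lemma \ref{Lem:jump}, $\B(\la)\cup\{0\}$ is stable under the $\te_i$. Moreover, for $b\in\B(\la)$, the element $\tf_ib$ leaves $\B(\la)$ exactly when $\kappa_i(b)=0$ and $\ve_i^*(b)=\la_i$, that is, when $\vp_i(b)+\la_i=0$. The image of $B(\la)$ has the same two properties, by normality. So the two sets agree, by induction on the height.
\par
The character does not depend on $R$ and $\bq$. For $R=\Q$ and all $q_{ij}=1$, $V(\la)$ is the maximal integrable $\g$-module of highest weight $\la$. Kumar and Mathieu proved the Weyl-Kac formula for this module for every $C$ (\cite{Kum02}, Section 8.3; \cite{Mat88}).
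\par
(2) Let $W=V(\la)\ts V(\mu)$, and list the $b$ of (\ref{Eq:LR}) as $b_1,b_2,\dots$ by weakly increasing height. By the formula for the action of $F_i^{(n)}$, the quotient $W/(U_\bq^-)_+W$ is spanned by $v_\la\ts V(\mu)$. In this quotient $v\ts F_i^{(n)}v'$ is a multiple of $F_i^{(n)}v\ts v'$, by induction on $n$. So $v_\la\ts bv_\mu$ vanishes in it whenever $\ve_i(b)>\la_i$ for some $i$. Hence the vectors $w_k=v_\la\ts b_kv_\mu$ generate $W$ over $U_\bq^-$.
\par
Put $W_k=\sum_{l\leq k}U_\bq^-w_l$. For $n>0$, the vector $E_i^{(n)}w_k$ lies in $W_{k-1}$ for reasons of weight. So the $W_k$ are submodules, and by (1), $W_k/W_{k-1}$ is a quotient of $V(\la+\wt b_k)$. By (\ref{Eq:LR}), the resulting spanning set of each weight space of $W$ has as many elements as the rank of this free module. It is therefore a basis, and $W_k/W_{k-1}\cong V(\la+\wt b_k)$.
\end{proof}

\section{Application: the deformations of $U(\n)$}\label{Sec:rigid}

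\subsection{Statement}
Let $\mathbb{K}$ be a field of characteristic $0$ and $O=\mathbb{K}[[\hbar]]$. A graded deformation of $U(\n)$ is a $Q_+$-graded $O$-algebra $D$, with free components of finite rank, such that $D/\hbar D\cong\mathbb{K}\ts U(\n)$ as graded algebras. No coproduct is assumed. Any flat graded family over the local ring of $\mathbb{K}[q]$ at $q=1$ with special fibre $\mathbb{K}\ts U(\n)$ gives one by completion.
\par
Let $\LL$ be an algebraic closure of $\mathbb{K}((\hbar))$, and let $\Omega\subset\LL^\times$ be the group of those $s$ for which $s-1$ has positive valuation. It is torsion free, so we can fix a total order on $\Omega$ compatible with the product.

\begin{theorem}\label{Thm:rigid}
Let $D$ be a graded deformation of $U(\n)$. There is a matrix $\bq$ of type $C$ with entries in $\Omega$ such that $\LL\ts_OD\cong U_\bq^-$ as graded algebras. If $C$ is indecomposable and non-symmetrizable, then $D$ is isomorphic to $O\ts U(\n)$ with its product twisted by a bicharacter.
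\end{theorem}

Lift the $f_i$ to homogeneous generators $F_i$ of $D$. As $D$ is free, the Serre relations lift to relations $\rho_{ij}$ of degree $(a_{ij}+1)\al_i+\al_j$, and these define $D$ by Nakayama's lemma. Let $X$ and $Y$ be the left and right multiplications by $F_i$. Up to a unit,
$$\rho_{ij}=P_{ij}(X,Y)F_j,\qquad P_{ij}(X,Y)=\prod_{s\in\Sigma_{ij}}(X-sY),$$
where $\Sigma_{ij}$ is a multiset of $a_{ij}+1$ elements of $\Omega$. Suppose that for some $\bq$ of type $C$ with entries in $\Omega$ we have
\begin{equation}\label{Eq:prog}
\Sigma_{ij}=\{q_{ij},\,q_{ij}q_i,\,\dots,\,q_{ij}q_i^{a_{ij}}\}\quad\text{for all }i\neq j.
\end{equation}
Then $\rho_{ij}$ is proportional to $S_{ij}^{1,a_{ij}+1}$. Quantum factorials do not vanish in $\LL$, so these elements generate $\fJ$ by (\ref{Eq:ad1}), and $\LL\ts D=U_\bq^-$. Our task is to prove (\ref{Eq:prog}).

\begin{lemma}\label{Lem:bound}
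Let $D'$ be the $O$-algebra generated by the $F_l$, $l\in I$, in one of the following situations:
\begin{enumerate}
\item $I=\{i,j\}$, $c_{ij}\neq0$, the only relation is $\rho_{ij}$, and $\rho=\rho_{ji}$;
\item $I=\{i,j,k\}$, $c_{ij}c_{ik}\neq0$, the relations are $\rho_{ij},\rho_{ji},\rho_{ik},\rho_{ki}$, and $\rho=\rho_{jk}$.
\end{enumerate}
Put $\ell=-\langle h_i,|\rho|\rangle$. Then $\rho\in\LL\ts D'$ is killed by a non-zero form of degree $\ell+1$ in $X$ and $Y$.
\end{lemma}

\begin{proof}
The kernel $Z$ of $D'\ra D$ is a direct summand over $O$. In the degrees $|\rho|+\Z\al_i$, the space $Z/\hbar Z$ is spanned by the $f_i^a\rho_0f_i^b$, where $\rho_0$ is the Serre element to which $\rho$ reduces. This element is killed by $\ad e_i$ and has $h_i$-weight $\ell$. Modulo the Serre relations of index $i$, the operator $\ad f_i$ is locally nilpotent, so $(\ad f_i)^{\ell+1}\rho_0=0$ by $\mathfrak{sl}_2$-theory. Hence $Z$ is generated by $\ell+1$ elements in degree $|\rho|+(\ell+1)\al_i$. The $\ell+2$ elements $F_i^a\rho F_i^b$ with $a+b=\ell+1$ are thus linearly dependent.
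\end{proof}

\subsection{Rank two}

\begin{proposition}\label{Prop:two}
Suppose that $c_{ij}\neq0$. Then $\Sigma_{ij}$ is a geometric progression, possibly of ratio $1$, and $\max\Sigma_{ij}\cdot\min\Sigma_{ji}=1$.
\end{proposition}

\begin{proof}
We may assume that $I=\{i,j\}$. We show that $\Sigma=\Sigma_{ij}$ is a progression and that the inverses of its two ends lie in $\Sigma_{ji}$. The last assertion then follows by exchanging $i$ and $j$.
\par
Put $a=a_{ij}$ and $m=a_{ji}+1\geq2$. In situation (1) of Lemma \ref{Lem:bound}, write $x_0^{n_0}\cdots x_m^{n_m}$ for $F_i^{n_0}F_jF_i^{n_1}\cdots F_jF_i^{n_m}$. The span of these monomials in $\LL\ts D'$ is
$$\LL[x_0,\dots,x_m]\big/\bigl(P_{ij}(x_{l-1},x_l)\mid1\leq l\leq m\bigr).$$
Here $X=x_0$, $Y=x_m$ and $\rho=\sum_lc_lx_l$, where $P_{ji}(u,v)=\sum_lc_lu^lv^{m-l}$. The $c_l$ are non-zero, as they reduce to signed binomial coefficients. Setting $x_m=1$ and $t_l=x_{l-1}/x_l$, we obtain the algebra
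$$A=\bigotimes_{l=1}^m\LL[t_l]\Big/\prod_{s\in\Sigma}(t_l-s).$$
Let $t=x_0=t_1\cdots t_m$, and let $g$ generate the annihilator of $\rho\in A$ in $\LL[t]$. By Lemma \ref{Lem:bound}, $g\neq0$ and $\deg g\leq ma-1$.
\par
Let $e(s)$ be the multiplicity of $s$ in $\Sigma$, and $e'(s)$ that of $s^{-1}$ in $\Sigma_{ji}$. For a point $\bs=(s_1,\dots,s_m)$ with coordinates in $\Sigma$, let $o(\bs)$ be the multiplicity of $s_1\cdots s_m$ as a root of $g$. In the local factor $A_\bs$ of $A$, the element $t-s_1\cdots s_m$ has nilpotency index $w(\bs)=1+\sum_l(e(s_l)-1)$. We claim that
\begin{equation}\label{Eq:order}
o(\bs)\geq w(\bs)\ \text{ if $\bs$ is not constant},\qquad o(\bs)\geq w(\bs)-e'(s)\ \text{ if }\bs=(s,\dots,s).
\end{equation}
If $\rho(\bs)\neq0$, then $\rho$ is a unit of $A_\bs$ and $o(\bs)\geq w(\bs)$. If $s_l\neq s_{l+1}$, exchanging these coordinates changes $x_l$ and no other $x_k$. So $\rho$ is non-zero at one of the two points, and they have the same $o$ and $w$. This proves the first inequality.
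\par
At a constant point, $\rho(\bs)=P_{ji}(1,s)$. The second inequality is therefore clear unless $e'(s)\geq1$ and $e=e(s)\geq2$. In that case put $t_l=s(1+u_l)$. Then $A_\bs=\LL[u_1,\dots,u_m]/(u_l^e)$ has top degree $N=w(\bs)-1\geq2$. The linear part of $t-s^m$ is proportional to $u=\sum u_l$. That of $\rho$ is $\rho_1=\sum\gamma_lu_l$, with $\gamma_1=c_0s^m\neq0$. Viewing $A_\bs$ as a tensor product of irreducible $\mathfrak{sl}_2$-modules, we see that $u^{N-2}\rho_1\neq0$. So $o(\bs)\geq w(\bs)-2$. If $e'(s)=1$, then $\sum\gamma_l\neq0$, and $u^{N-1}\rho_1=\frac1m(\sum\gamma_l)u^N\neq0$. So $o(\bs)\geq w(\bs)-1$. This proves (\ref{Eq:order}).
\par
Let $\s_0<\dots<\s_r$ be the distinct elements of $\Sigma$. If $r=0$, then $w=ma+1>\deg g$. So $e'(\s_0)>0$ and we are done. Let $r\geq1$. Form a chain of points from $(\s_0,\dots,\s_0)$ to $(\s_r,\dots,\s_r)$ by raising the first coordinate step by step, then the second, and so on. The products of the coordinates increase strictly, and only the two ends are constant. The sum of $w$ along the chain is
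$$ma+1+r\tbinom m2\bigl(e(\s_0)+e(\s_r)-2\bigr).$$
Since $e'(\s_0)+e'(\s_r)\leq m<2+\binom m2$, the bound on $\deg g$ and (\ref{Eq:order}) force $e(\s_0)=e(\s_r)=1$. The interior points of the chain then contribute $ma-1$ to this sum. So they account for all the roots of $g$, with $o=w$. At the two ends $o=0$, and (\ref{Eq:order}) gives $\s_0^{-1},\s_r^{-1}\in\Sigma_{ji}$.
\par
For $1\leq p<r$, the point $(\s_p,\s_1,\s_0,\dots,\s_0)$ satisfies $o\geq w\geq e(\s_p)$. Indeed it is constant only if $m=2$ and $p=1$, and then $e'(\s_1)=0$ because $\Sigma_{ji}=\{\s_0^{-1},\s_r^{-1}\}$. Its product is thus a product from the chain, lying strictly between $\s_p\s_0^{m-1}$ and $\s_r\s_1\s_0^{m-2}$. Hence $\s_p\s_1/\s_0\in\{\s_{p+1},\dots,\s_r\}$. These elements increase with $p$, so $\s_p\s_1/\s_0=\s_{p+1}$. Comparing multiplicities gives $e(\s_p)\leq e(\s_{p+1})$, so all multiplicities are $1$.
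\end{proof}

Theorem \ref{Thm:rigid} is now proved in rank two. It remains to compare the ratios on different edges.

\subsection{Rank three}

\begin{proposition}\label{Prop:three}
If $i,j,k$ are distinct and $c_{ij}c_{ik}\neq0$, then the progressions $\Sigma_{ij}$ and $\Sigma_{ik}$ have the same ratio.
\end{proposition}

\begin{proof}
Let $q,q'\geq1$ be the two ratios, and let $D'$ be as in situation (2) of Lemma \ref{Lem:bound}. Write $\LL\ts D_{\{i,j\}}=\LL[F_i]\oplus M_j$, where $M_j$ is the ideal generated by $F_j$, and define $M_k$ in the same way. Then $\LL\ts D'$ is the amalgamated product of these two algebras over $\LL[F_i]$. So it is the direct sum of $\LL[F_i]$ and the alternating tensor products of $M_j$ and $M_k$ over $\LL[F_i]$. The component of $\rho_{jk}$ in $M_j\ts M_k$ is $F_j^n\ts F_k$, where $n=a_{jk}+1$.
\par
We know that $\LL\ts D_{\{i,j\}}$ is a quantization. In it, $S_{ij}^{n,l}$ vanishes for $l>na_{ij}$, and by (\ref{Eq:E4}) it does not vanish for $0\leq l\leq na_{ij}$. By Lemma \ref{Lem:coinv}, the $\LL[F_i]$-bimodule generated by $F_j^n$ is therefore $\LL[x_0,x_1]/\prod_{s\in\Sigma}(x_0-sx_1)$, where $\Sigma$ is a progression of ratio $q$ with $na_{ij}+1$ terms. The bimodule generated by $F_k$ is $\LL[x_1,x_2]/(P_{ik}(x_1,x_2))$. It is a direct summand of $M_k$ and is free over $\LL[x_1]$. So the tensor product of these two bimodules embeds in $M_j\ts M_k$.
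\par
Set $x_2=1$. By Lemma \ref{Lem:bound}, the minimal polynomial of $t_1t_2$ in
$$\LL[t_1]\Big/\prod_{s\in\Sigma}(t_1-s)\ \ts\ \LL[t_2]\Big/\prod_{s\in\Sigma_{ik}}(t_2-s)$$
has degree at most $|\Sigma|+|\Sigma_{ik}|-1$. Both multisets have at least two terms. If exactly one of $q,q'$ equals $1$, this degree is $|\Sigma||\Sigma_{ik}|$, which is too large. Suppose that $q,q'>1$, and rescale both progressions so that they start at $1$. Their products contain an increasing chain $1,q,qq',\dots$ with $|\Sigma|+|\Sigma_{ik}|-1$ terms. This chain must contain $q'$, so $q'=q$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm:rigid}]
Let $q_i\geq1$ be the common ratio of the $\Sigma_{ij}$ with $c_{ij}<0$, and $q_i=1$ if there is no such $j$. Put $q_{ij}=\min\Sigma_{ij}$. Then (\ref{Eq:prog}) holds. Condition (\ref{Eq:Cartan}) follows from Proposition \ref{Prop:two} if $c_{ij}<0$, and from the proportionality of $\rho_{ij}$ and $\rho_{ji}$ if $c_{ij}=0$. This proves the first assertion.
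\par
If $C$ is indecomposable and non-symmetrizable, Lemma \ref{Lem:Gamma} gives $q_i=1$ for all $i$, since $\Omega$ is torsion free. So $P_{ij}=(X-q_{ij}Y)^{a_{ij}+1}$, with $q_{ij}\in O$ and $q_{ij}q_{ji}=1$. Let $\beta$ be the bicharacter with $\beta(\al_i,\al_j)=q_{ij}$ for $i<j$ and $\beta(\al_i,\al_j)=1$ otherwise. The $\rho_{ij}$ are then the defining relations of $O\ts U(\n)$ for the product $x*y=\beta(|x|,|y|)xy$.
\end{proof}

\end{document}
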